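\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\calclayout

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\M}{\mathcal{M}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Uniform spectral gap for mixing Anosov flows in dimension $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the spectral gap of a smooth mixing Anosov flow on a closed $3$-manifold is stable under perturbation: all nearby vector fields, volume preserving or not, share a strip free of nonzero Ruelle resonances and mix exponentially with the same constants. The same holds with a potential. Uniformity was known near a generic volume preserving flow, under a condition which excludes the contact flows. We treat those by a sum-product estimate for triangular matrices.
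\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the behaviour of the spectral gap of an Anosov flow when the vector field is perturbed. For contact Anosov flows, the Ruelle spectrum at high frequency is well understood. Tsujii \cite{Ts1} and Nonnenmacher--Zworski \cite{NoZw} found an explicit strip containing finitely many resonances, Faure--Tsujii \cite{FaTs} found the band structure, and Ceki\'c--Guillarmou \cite{CeGu} gave a short proof for the first band in dimension $3$. These arguments need the contact form, which a typical perturbation, even a time change, destroys. We show that in dimension $3$ a gap of fixed size survives all small perturbations, for contact flows and in fact for every mixing Anosov flow.

Let $\M$ be a closed connected $3$-manifold and $X$ a smooth vector field whose flow $\varphi_t$ is Anosov, with splitting $T\M=\rr X\oplus E_u\oplus E_s$. For $V\in C^\infty(\M)$, the resolvent $(-X+V-s)^{-1}:C^\infty(\M)\to\mc D'(\M)$ continues meromorphically to $\mathbb C$ by \cite{BuLi,FaSj}. Its poles are the \emph{Ruelle resonances} of $-X+V$. If the flow is transitive, we write $\mu_X$ for its SRB measure.

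\begin{theo}\label{th1}
Let $X_0$ be a smooth vector field generating a topologically mixing Anosov flow on $\M$. There are $N\in\mathbb N$, a $C^N$ neighbourhood $\mc U$ of $X_0$ in the space of smooth vector fields, and $C,\gamma>0$, such that for every $X\in\mc U$ the only Ruelle resonance of $-X$ in $\{\Re s>-\gamma\}$ is $0$, and
\begin{equation}\label{mix}
\Big|\int f_1\,(f_2\circ\varphi_t)\,d\mu_X-\int f_1\,d\mu_X\int f_2\,d\mu_X\Big|\le Ce^{-\gamma t}\|f_1\|_{C^1}\|f_2\|_{C^1}
\end{equation}
for all $t\ge0$ and $f_1,f_2\in C^1(\M)$. If $X_0$ is contact, one can take $N=4$.
\end{theo}

Mixing of $X_0$ is clearly necessary, so the theorem identifies exactly where the gap is stable. It gives uniform constants on every $C^\infty$-compact family of mixing Anosov flows. For example, the magnetic flows and Gaussian thermostats of a negatively curved surface mix at a rate which stays bounded below as the field tends to $0$. Our $\gamma$ is not explicit, and we do not claim that the bands persist.

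Exponential mixing was proved by Dolgopyat \cite{Do} for geodesic flows of negatively curved surfaces, by Liverani \cite{Liv} for contact Anosov flows, and by Tsujii--Zhang \cite{TsZh1} for each individual smooth mixing Anosov flow in dimension $3$. See \cite{BuWa,KMNW} for non-contact flows in higher dimension. Resonances in a bounded region vary continuously with the flow \cite{BuLi}, but this does not prevent resonances of high frequency from approaching the imaginary axis as $X\to X_0$. The closest earlier result is due to Tsujii \cite{Ts2}, who obtained locally uniform constants on an open dense set of volume preserving flows. Tsujii--Zhang \cite{TsZh2} extended this to dissipative perturbations of generic volume preserving flows, and even to perturbations of their time-one maps. Both works rest on a non-integrability condition which, as is pointed out in \cite[Section 2]{Ts2}, fails for every contact flow.

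The difficulty near a contact flow is the following. At frequency $1/h$, Dolgopyat's method draws its cancellations from the temporal function of rectangles of area about $h$. For a contact flow this function is the area. After a volume preserving perturbation of size $\eps$, it is roughly the area times $1+\eps B$, where $B$ is a Birkhoff sum of length comparable to $|\log h|$ (compare \cite{FoHa,Ts2}). When $|\log h|\gg1/\eps$, the perturbation can cancel the contact term.

Our proof goes as follows. We use the templates of \cite{Ts2,TsZh1}, which describe $E_u\oplus E_s$ along stable or unstable curves. If a template of $X_0$ is not polynomial, we run a version of Dolgopyat's argument which uses this template only (Section \ref{s:rough}). Otherwise $X_0$ preserves a volume and has no global cross-section (Section \ref{s:contact}). For $X$ near such a flow, the temporal function across a long piece of orbit is approximately a coefficient $\eta M_1\cdots M_k\xi$ of a product of triangular $2\times2$ matrices, whose diagonal entries are the stable and unstable Jacobians. We show that this coefficient cannot degenerate on all of a chain of overlapping pieces. This yields rectangles whose temporal function is larger than $h$ by a small power of $1/h$, which is too large for Dolgopyat's method. We then apply the same chain argument to the Jacobians in place of the return time, and find that they do not concentrate. The cancellation now comes from a sum-product estimate for triangular matrices, proved in Appendix \ref{app}.

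The use of Bourgain's sum-product theorem \cite{Bo} for spectral gaps goes back to Bourgain--Dyatlov \cite{BoDy}, and Khalil \cite{Kh} used additive combinatorics to prove exponential mixing. Leclerc \cite{Le} combined sum-product estimates with the temporal function of the Jacobian to obtain Fourier decay of equilibrium states.

The argument allows a potential. Let $\Pr(V)$ be the pressure of $V$ for the flow of $X$. Put $\nu_u:=\pl_t|_{t=0}\log\|d\varphi_t|_{E_u}\|$, $\nu_s:=-\pl_t|_{t=0}\log\|d\varphi_t|_{E_s}\|$, and
\[\zeta_{X,V}(s):=\prod_{\mc O}\big(1-e^{\int_{\mc O}(V-s)dt}\big)^{-1},\]
the product being over the primitive closed orbits.

\begin{theo}\label{th2}
Let $X_0$ and $N$ be as in Theorem \ref{th1}, and let $\mc B$ be a bounded set of real functions in a H\"older space on $\M$. There are a $C^N$ neighbourhood $\mc U$ of $X_0$ and $C,\gamma>0$ such that for all $X\in\mc U$ and $V\in\mc B$:
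\begin{itemize}
\item[1.] the equilibrium state of $V$ satisfies \eqref{mix};
\item[2.] $\zeta_{X,V}$ is holomorphic and nonzero in $\{\Re s>\Pr(V)-\gamma\}$, except for a simple pole at $\Pr(V)$;
\item[3.] if $V$ is smooth, $s_0:=\Pr(V-\nu_s)$ is the only Ruelle resonance of $-X+V$ in $\{\Re s>s_0-\gamma\}$.
\end{itemize}
\end{theo}

\section{Anosov flows, temporal functions and exponential sums}

\subsection{Dynamical background}
The neighbourhood $\mc U$ will be shrunk finitely many times, and all constants are uniform in $X\in\mc U$. The numbers $\Lambda\geq1$ and $\theta\in(0,1)$ depend only on $X_0$, and $\theta$ will be decreased finitely many times. We need $N>4$ only in Section \ref{s:rough}.

On a disc transverse to $X$, the weak foliations cut out unstable and stable curves, with unit tangent fields $U_-$ and $U_+$. The fields $U_\pm$ and the curvatures $\nabla_{U_\pm}U_\pm$ are bounded in $C^{1+\theta}$. This follows from the $C^r$ section theorem \cite{HPS}, applied to $1$-jets and then to $2$-jets of curves. Indeed, if $\la_u>1>\la_s$ are the local multipliers, slopes and curvatures near the unstable direction are contracted by $\la_s/\la_u$ and $\la_s/\la_u^2$, both smaller than $\la_s^{1+\theta}$. The stable case is symmetric. A \emph{rectangle} is the local product of an unstable arc and a stable arc.

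By \cite{Ra}, $X_0$ has a Markov family of small rectangles $R_a$, contained in smooth transverse discs $D_a$. Let $(\Sigma,\sigma)$ be the associated two-sided shift. Inserting translates of one rectangle along the flow if necessary, we may assume that it is mixing. By structural stability, every $X\in\mc U$ has a Markov family in the same discs, with the same shift, depending continuously on $X$. Let $f$ be the return map and $\tau$ the return time.

Choose $C^{1+\theta}$ coordinates $(x,y)$ near $R_a$ in which $R_a=[0,1]^2$, $x$ is constant on stable curves and $y$ is constant on unstable curves. The branch of $f$ from $R_a$ to $R_b$ has the form $f(u_{ab}(x),y)=(x,s_{ab}(y))$. The orbit coded by $\om\in\Sigma$ has coordinates $(x_k,y_k)$, where $x_k$ depends on $(\om_i)_{i\ge k}$ and $y_k$ on $(\om_i)_{i\le k}$. Set
\[p_k:=u'_{\om_k\om_{k+1}}(x_{k+1}),\quad r_k:=s'_{\om_k\om_{k+1}}(y_k),\quad p_{i,j}:=p_i\cdots p_{j-1},\quad\la_{i,j}:=|p_{i,j}|.\]
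Both $\la_{i,j}$ and $|r_i\cdots r_{j-1}|$ lie between $C^{-1}e^{-\Lambda(j-i)}$ and $Ce^{-\theta(j-i)}$. We use bounded distortion freely.

We shall consider three functions:
\[\phi\in\{\tau,j_u,j_s\},\qquad j_u:=\log|df\,U_-|,\quad j_s:=-\log|df\,U_+|.\]
On $\Sigma$, the functions $j_u+\log|p_0|$ and $j_s+\log|r_0|$ are H\"older coboundaries. We write $\phi(\sigma^k\om)=\phi_k(x_{k+1},y_k)$, where the function $\phi_k$ on $[0,1]^2$ depends only on $\om_k\om_{k+1}$.

\begin{lemm}\label{l:reg}
The derivatives $\pl_x\phi_k$, $\pl_y\phi_k$ and $\pl_x\pl_y\phi_k$ exist, are bounded in $C^\theta$, and depend continuously on $X$ in $C^0$.
\end{lemm}
\begin{proof}
Since $x$ is invariant under the flow of the $C^1$ field $U_+$, the function $\rho:=U_-x$ is differentiable along $U_+$, with $U_+\rho=dx([U_+,U_-])\in C^\theta$. For $\phi=\tau$ or $j_u$, both $\phi$ and $U_-\phi$ are $C^{1+\theta}$. Thus $\pl_x\phi=U_-\phi/\rho$ has a $C^\theta$ derivative in $y$, and Schwarz's theorem applies. The case of $j_s$ is symmetric. Continuity in $X$ follows from these bounds and the continuity of $\phi_k$ in $X$.
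\end{proof}

\subsection{Temporal functions}
Let $i\le j$. Suppose that $\om'=\om$ on $[i,\infty)$ and $\om''=\om$ on $(-\infty,j]$, and let $\om'''$ have the past of $\om'$ and the future of $\om''$. The \emph{temporal function} of $\phi$ is
\begin{equation}\label{Delta}
\Delta_\phi:=\sum_{k\in\zz}\big(\phi(\sigma^k\om)-\phi(\sigma^k\om')-\phi(\sigma^k\om'')+\phi(\sigma^k\om''')\big).
\end{equation}
Up to a coboundary, $\phi=\int_0^\tau\nu\circ\varphi_t\,dt$ with $\nu=1$, $\nu_u$ or $\nu_s$. Lift the flow to $\M\times\rr$ by $(z,v)\mapsto(\varphi_tz,v+\int_0^t\nu(\varphi_sz)ds)$. The weak stable and unstable leaves lift to local graphs. Up to sign, \eqref{Delta} is the holonomy $\Delta_\phi(Q)$ of these lifts around the rectangle $Q$ whose corners are coded by the four sequences. This holonomy is defined for all small rectangles, is additive, and does not change when $Q$ slides along the flow. Every small rectangle can be cut into finitely many rectangles which slide into the $R_a$.

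Let $\alpha$ be the $C^\theta$ one-form with $\alpha(X)=1$ and $\ker\alpha=E_u\oplus E_s$. On the discs we have $f^*\alpha=\alpha+d\tau$. Iterating this forwards on stable arcs and backwards on unstable arcs gives
\begin{equation}\label{oint}
\Delta_\tau(Q)=\pm\oint_{\pl Q}\alpha.
\end{equation}
The next lemma is a variant of an argument of Plante \cite{Pl}.

\begin{lemm}\label{l:plante}
If $\Delta_\phi$ vanishes identically, the flow has a global cross-section. If $\Delta_\tau$ vanishes identically, the flow is not mixing.
\end{lemm}
\begin{proof}
The holonomy of every small rectangle vanishes. Hence $\M$ is covered by open sets $O_i$ carrying continuous functions $g_i$ whose graphs are saturated by both lifted foliations. We have $Xg_i=\nu$, and $g_i-g_j$ is locally constant. If $(\chi_j)$ is a smooth partition of unity, the forms $d(g_i-\sum_j\chi_jg_j)$ define a smooth closed form $\vartheta$, with $\int_0^T\vartheta(X)\circ\varphi_t\,dt=\int_0^T\nu\circ\varphi_t\,dt+O(1)$. This is positive for large $T$. Averaging $\vartheta$ along the flow and approximating its class by a rational one gives a global cross-section. The return map is an Anosov surface diffeomorphism, so $\M$ is a hyperbolic torus bundle and $H_1(\M)$ has rank one. If $\nu=1$, the lengths of closed orbits are periods of $\vartheta$. They lie in a discrete subgroup of $\rr$, so the flow is not mixing.
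\end{proof}

\subsection{The main estimate}
Fix a bounded set $\mc G$ of real functions in a H\"older space on $\Sigma$, and let $g\in\mc G$. A \emph{block} is a finite interval of $\zz$. Given $\om\in\Sigma$ and non-adjacent blocks $B_1<\dots<B_m$, let $\Omega_t$ be the set of words which can be substituted into $\om$ on $B_t$. We write $\om[w]$ for the result of substituting $w=(w_1,\dots,w_m)$, and $\om[w_t]$ when only $w_t$ is substituted. For a H\"older function $\psi$ on $\Sigma$, put
\[S_\psi(w):=\sum_{k\in\zz}\big(\psi(\sigma^k\om[w])-\psi(\sigma^k\om)\big).\]
Adding a H\"older coboundary to $\psi$ does not change $S_\psi$. We equip $\Omega_t$ with the probability measure $\mu_t$ proportional to $e^{S_g(w_t)}$, and take the $w_t$ independent.

We record two elementary facts about a long block, of length $\ell$.
\begin{itemize}
\item[(F1)] Changing boundedly many symbols changes the weight of a word by a bounded factor. Thus, away from the ends of the block and given the symbols on one side of a site, each admissible continuation of bounded length has probability bounded below. In particular each word has measure at most $e^{-\beta_0\ell}$, for some $\beta_0\in(0,1)$ depending on $\mc G$.
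\item[(F2)] Let $j$ be the site preceding the block. For each word $w$, at most three words $w'$ satisfy $|x_j(\om[w])-x_j(\om[w'])|\le ce^{-\Lambda\ell}$, because the cylinder intervals have disjoint interiors. The same holds for $y_i$, where $i$ is the site following the block.
\end{itemize}

\begin{prop}\label{p:main}
There are $\mc U$ and $h_0,c,C>0$ such that for $X\in\mc U$ and $h<h_0$ the following holds. To every $\om\in\Sigma$ one can attach at most $C$ blocks in $[-C|\log h|,C|\log h|]$, at mutual distances at least $c|\log h|$, so that the same blocks are attached to all the sequences $\om[w]$, and
\[|\EE\,e^{iS_\tau(w)/h}|\le h^c\quad\text{for all }g\in\mc G.\]
\end{prop}

This statement is symmetric under time reversal. Its proof occupies the next two sections.

\section{Templates and the non-polynomial case}\label{s:rough}

\subsection{Templates}
The objects of this subsection, and the alternative they lead to, come from \cite{Ts2,TsZh1}. We derive what we need in order to control the dependence on $X$.

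Let $\Gamma_\om$ be the stable arc $\{x=x_0(\om)\}$ of $R_{\om_0}$. Parametrize it by $t\in[0,1]$, with $dt$ proportional to arclength times $\exp\sum_{k\ge0}(j_s(f^kz_0)-j_s(f^kz))$. Then $f:\Gamma_\om\to\Gamma_{\sigma\om}$ is affine. Choose smooth coordinates on each $D_a$ in which the stable curves are graphs over the vertical axis, and let $Z$ be the horizontal vector field with $dx(Z)=1$.

We call an object \emph{leafwise smooth} if its derivatives along stable curves, up to any prescribed order, are uniformly bounded when $N$ is large enough. The parameter $t$ is leafwise smooth, and so is $\alpha(U_+)=-\sum_{k\ge0}d\tau(df^kU_+)$. The same holds for $Z$: since $dx=p_{0,m}(f^m)^*dx$ along $\Gamma_\om$, the norm of $dx$ there is a constant times a convergent product of ratios of normal expansion factors. Now $df\,Z-p_0^{-1}Z$ is a leafwise smooth multiple of $U_+$, and $f^*\alpha=\alpha+d\tau$. Therefore
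\[G:=p_0^{-1}\alpha(Z)\circ f-\alpha(Z)\]
is leafwise smooth.

Let $\mc P$ be the space of polynomials in $t$ of degree at most $d$, where $d$ is large in terms of $\Lambda$ and $\theta$. Let $\mc R$ be the operator subtracting the Taylor polynomial of degree $d$ at $t=0$. The \emph{template} is
\begin{equation}\label{templ}
W_\om:=\alpha(Z)|_{\Gamma_\om}+\sum_{k\ge0}\mc R\big(p_{0,k}^{-1}\,G\circ f^k|_{\Gamma_\om}\big)\in C^0([0,1]).
\end{equation}
As $f^k$ is affine, the $k$-th term is $O(e^{(\Lambda-\theta d)k})$ in $C^{d+1}$. Hence $W_\om$ is continuous in $(\om,X)$, and
\begin{equation}\label{cov}
W_\om=p_{0,m}^{-1}\alpha(Z)\circ f^m+O(e^{(\Lambda-\theta d)m}),\qquad W_{\sigma\om}\circ f=p_0W_\om\qquad\text{modulo }\mc P.
\end{equation}

\begin{lemm}\label{l:templ}
Suppose $\om''=\om$ on $[0,n]$. Let $Q(t)$ be the rectangle between $\Gamma_\om$ and $\Gamma_{\om''}$ with side $[0,t]$ on $\Gamma_\om$. Then, as functions of $t$,
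\[\Delta_\tau(Q(t))=\pm\big(x_0(\om'')-x_0(\om)\big)W_\om(t)+O(\la_{0,n}^{1+\theta/2})\quad\text{modulo }\mc P.\]
\end{lemm}
\begin{proof}
Choose $m\le n$ with $e^{\Lambda m}\asymp\la_{0,n}^{-\theta/4}$. The width $\delta:=x_m(\om'')-x_m(\om)$ of $f^mQ(t)$ satisfies $|\delta|^{1+\theta}\le C\la_{0,n}^{1+\theta/2}$. Apply \eqref{oint} to $f^mQ(t)$. Replace its moving unstable side by the horizontal segment which starts at the same point of $\Gamma_{\sigma^m\om}$ and ends on the other stable curve. The error is the integral of $\alpha$ over a loop of length $O(\delta)$, hence $O(|\delta|^{1+\theta})$. With the same error, the integral over the segment is
\[\delta\,\alpha(Z)\circ f^m=\big(x_0(\om'')-x_0(\om)\big)\,p_{0,m}^{-1}\alpha(Z)\circ f^m+O(|\delta|^{1+\theta}).\]
The integrals over the stable sides are leafwise smooth functions of the parameter of $\Gamma_{\sigma^m\om}$, which ranges over an interval of length $O(e^{-\theta m})$. They are thus within $O(e^{-\theta dm})$ of $\mc P$. We conclude by \eqref{cov}, since $e^{(\Lambda-\theta d)m}\le C\la_{0,n}^2$ for $d$ large.
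\end{proof}

We call $X_0$ \emph{rough} if some template of $X_0$, or of $-X_0$, is not in $\mc P$.

\begin{lemm}\label{l:alt}
If the mixing flow $X_0$ is not rough, it preserves a volume and has no global cross-section.
\end{lemm}
\begin{proof}
By \eqref{templ}, $\alpha|_{D_a}$ is bounded in $C^2$ along the stable arcs of $R_a$, and likewise along the unstable arcs. Being continuous, it has continuous first derivatives along both, so it is $C^1$ inside $R_a$, with $d\alpha$ bounded. By \eqref{oint}, Stokes' theorem and Lemma \ref{l:plante}, $d\alpha$ is not identically zero. Since $f^*d\alpha=d\alpha$, the measure $|d\alpha|\,dt$ is finite, invariant and absolutely continuous. By \cite{LiSi} the flow preserves a volume, which is ergodic. The density of $|d\alpha|$ with respect to the induced area is therefore a positive constant. The local $3$-forms $\alpha\wedge d\alpha$ are invariant too. Passing to the orientation cover of $\M$ if necessary, ergodicity gives $d\alpha=c\,\iota_{X_0}{\rm vol}$ with $c\neq0$. By subdivision, $\oint_{\pl Q}\alpha=c\int_Q\iota_{X_0}{\rm vol}$ for every small rectangle $Q$. If there were a global cross-section, we could sum this over a Markov partition of the section and find that its area is zero.
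\end{proof}

\subsection{Oscillation in a finite-dimensional space of phases}
The next lemma is a form of Dolgopyat's argument, in the spirit of Dyatlov--Jin \cite{DyJi}. It requires no regularity of the law of the phase. This matters because the template of $-X$ may degenerate as $X\to X_0$.

Consider a tree of intervals of depth $n$ with root $[0,1]$, each interval $J$ being the union of its children $J'$. Let $J_0\supset\dots\supset J_n$ be a random branch with transition probabilities $\pi_{J'}\geq\pi_0>0$. Let $t\in J_n$ and $v\in\mathbb C$, $|v|\le1$, be random variables on the same space. Write $|\Phi|_J:=\sup_J\Phi-\inf_J\Phi$.

\begin{lemm}\label{l:tree}
There is an absolute constant $K_0\geq2$ with the following property. Let $\mc V$ be a finite-dimensional space of real continuous functions on $[0,1]$ such that
\begin{equation}\label{doubling}
c_0|\Phi|_J\le|\Phi|_{J'}\le K_0^{-1}|\Phi|_J
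\end{equation}
for all $\Phi\in\mc V$ and every child $J'$ of every $J$. Let $\Phi$ be a random element of $\mc V$, independent of the branch and of $(t,v)$. Assume that, for $|\cdot|_{J_0}$, its support has diameter at most $2^n$ and every set of diameter at most $1$ has probability at most $e^{-\delta n}$. Then
\[\EE_\Phi\big|\EE_{t,v}\,ve^{i\Phi(t)}\big|\le Ce^{-cn},\]
where $C,c>0$ depend only on $\pi_0,c_0,\delta$ and $\dim\mc V$.
\end{lemm}
\begin{proof}
Put $F_J(\Phi):=\EE[ve^{i\Phi(t)}\,|\,J]$ and
\[H_J(\Phi):=\sup_{\Psi\in\mc V}\frac{|F_J(\Phi+\Psi)|}{1+|\Psi|_J}.\]
Then $H_J\le\sum\pi_{J'}H_{J'}\le1$. For $t_0\in J$, the bounded function $s\mapsto e^{-is\Psi(t_0)}F_J(\Phi+s\Psi)$ has spectrum in $[-|\Psi|_J,|\Psi|_J]$, and its modulus is at most $(1+|s||\Psi|_J)H_J(\Phi)$. Writing its derivative as a convolution with a Schwartz function gives, with $C_1\geq1$ absolute,
\begin{equation}\label{bern}
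|F_J(\Phi+\Psi)-e^{i\Psi(t_0)}F_J(\Phi)|\le C_1|\Psi|_JH_J(\Phi)\qquad\text{if }|\Psi|_J\le1.
\end{equation}
Take $K_0:=8C_1$. For small $\eps>0$, let
\[\mc Z_J:=\Big\{\Phi:\ H_J(\Phi)>\sum\pi_{J'}H_{J'}(\Phi)-\eps\min_{J'}H_{J'}(\Phi)\Big\}.\]

\emph{Step 1: the set $\mc Z_J$ is sparse.} Let $\Phi\in\mc Z_J$, and let $\Psi$ realize the strict inequality. The numbers $z_{J'}:=F_{J'}(\Phi+\Psi)/(1+|\Psi|_J)$ satisfy
\[|z_{J'}|\le\frac{1+|\Psi|_J/2}{1+|\Psi|_J}H_{J'}(\Phi),\]
so $|\Psi|_J=O(\eps)$. If $\vartheta$ is the argument of $\sum\pi_{J'}z_{J'}$, then $\sum\pi_{J'}(H_{J'}-\Re e^{-i\vartheta}z_{J'})<\eps\min H_{J'}$, and all terms are nonnegative. Together with \eqref{bern}, this gives
\[F_{J'}(\Phi)=e^{i\vartheta(\Phi)}H_{J'}(\Phi)\big(1+O(\sqrt\eps)\big)\]
for all children, with $\vartheta(\Phi)$ independent of $J'$. Now let $\Phi$ and $\Phi+\Psi$ both lie in $\mc Z_J$, with $|\Psi|_J\le1$. By \eqref{bern} on the children, all values of $\Psi$ on $J$ are within $2C_1|\Psi|_J/K_0+O(\sqrt\eps)$ of one number modulo $2\pi$. Hence $|\Psi|_J=O(\sqrt\eps)$. We fix $\eps$ so that this gives $|\Psi|_J\le c_0$.

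\emph{Step 2: counting.} Fix a branch and $\mc K\subset\{1,\dots,n-1\}$. Cover the part of the support lying in $\bigcap_{k\in\mc K}\mc Z_{J_k}$ by subsets of $|\cdot|_{J_k}$-diameter at most $1$, for $k=n,\dots,0$ in turn. For $k=n$ one set suffices. Passing from $k$ to $k-1$ multiplies their number by at most a constant $C_2$, by \eqref{doubling}. By Step 1 it does not increase their number if $k\in\mc K$. So this part has probability at most $C_2^{n-|\mc K|}e^{-\delta n}$. Let $T$ be the number of $k\in\{1,\dots,n-1\}$ with $\Phi\notin\mc Z_{J_k}$. Summing over $\mc K$ gives $\PP(T\le\delta'n)\le Ce^{-\delta n/2}$ for small $\delta'>0$.

\emph{Step 3: contraction.} Fix $\Phi$. If $\Phi\notin\mc Z_J$, give weight $1-\eps$ to a child minimizing $H_{J'}(\Phi)$. Give weight $1$ to all other nodes, and let $\Pi$ be the product of the weights along the branch. By induction on the depth, $|F_{J_0}(\Phi)|\le\EE\,\Pi$ and $\EE[\Pi\,(1-\eps\pi_0)^{-T}]\le1$. Thus $\EE_\Phi|F_{J_0}(\Phi)|\le\PP(T\le\delta'n)+(1-\eps\pi_0)^{\delta'n}$.
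\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main} when $X_0$ is rough]
By symmetry we may assume that some $W_\om$ is not in $\mc P$. Then none is: by \eqref{cov} and continuity, the set of futures with $W_\om\in\mc P$ is closed and contains all preimages of its elements, and the preimages of any future are dense. Hence, for $X$ near $X_0$, the spaces $\mc V_\om:=\mc P+\rr W_\om$ have dimension $d+2$ and vary continuously.

Subdivide $\Gamma_\om$ into the cylinder intervals determined by the symbols on $[-kL,0]$, $k\geq0$. By \eqref{cov}, the restriction of $\mc V_\om$ to such an interval is, after an affine change of variable, another space $\mc V_{\om'}$. In particular, restriction is injective modulo constants. For $X_0$ and $L$ large, equicontinuity gives the upper bound in \eqref{doubling} with room to spare, and compactness gives the lower bound. Both persist for $X\in\mc U$.

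Let $j$ be the first positive integer with $\la_{0,j}\le h^{1-\theta/4}$. Take
\[B_1:=[-2nL,-1],\quad B_2:=[j+1,j+\ell],\qquad n:=\lceil2|\log h|\rceil,\quad\ell:=\Big\lfloor\frac{\theta|\log h|}{16\Lambda}\Big\rfloor,\]
where, to define $j$, we replace $\la_{0,j}$ by its supremum over the cylinder $\om_0\dots\om_j$. This costs a bounded factor and makes $j$ independent of $w$. Let $t(w_1)$ be the point of $\Gamma_\om$ coded by $\om[w_1]$. The quantity $S_\tau(w_1,w_2)-S_\tau(w_1)-S_\tau(w_2)$ is a temporal function. By Lemma \ref{l:templ} it equals
\[h\,\Phi_{w_2}(t(w_1))+O(h^{1+\theta/8}),\]
where $\Phi_{w_2}\in\mc V_\om$ is $O(1/h)$ and has coefficient $\pm(x_0(\om[w_2])-x_0(\om))/h$ on $W_\om$. By (F2), a set of diameter at most $1$ contains $\Phi_{w_2}$ for at most three words $w_2$. By (F1), Lemma \ref{l:tree} applies with $v=e^{iS_\tau(w_1)/h}$, and it gives the result.
\end{proof}

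\section{Perturbations of contact flows}\label{s:contact}

In this section $X_0$ preserves a volume and has no global cross-section. By Lemma \ref{l:alt}, this is the remaining case. Contact flows have these two properties, the second by Stokes' theorem, so for them Section \ref{s:rough} is not needed.

\subsection{A triangular cocycle}
Fix $\phi\in\{\tau,j_u,j_s\}$ and define
\[A_k:=\begin{pmatrix}p_k&0\\ \pl_x\pl_y\phi_k(x_{k+1},y_k)&r_k\end{pmatrix},\qquad A_{i,j}:=A_i\cdots A_{j-1}.\]
For $X_0$ the return map preserves an area, so $|r_i\cdots r_{j-1}|\asymp\la_{i,j}$. By continuity, for every $\eps>0$ we can shrink $\mc U$ so that
\begin{equation}\label{conf}
\|A_{i,j}^{\pm1}\|\le C_\eps e^{\eps(j-i)}\la_{i,j}^{\pm1}.
\end{equation}
Let $P_k$ and $Q_k$ be the bounded solutions of $P_{k+1}=\pl_x\phi_k+p_kP_k$ and $Q_k=\pl_y\phi_k+r_kQ_{k+1}$. They are the termwise derivatives of $\sum_{i<k}\phi_i$ in $x_k$ and of $\sum_{i\ge k}\phi_i$ in $y_k$. Define the row vector $\eta_k:=(P_k,y_k)$ and the column vector $\xi_k:=(x_k,Q_k)^T$.

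\begin{lemm}\label{l:lin}
With the notation of \eqref{Delta}, the limits
\[\mathsf H_i:=\lim_{m\to+\infty}\big(\eta_m(\om')-\eta_m(\om)\big)A_{i,m}(\om)^{-1},\qquad\Xi_j:=\lim_{m\to-\infty}A_{m,j}(\om)^{-1}\big(\xi_m(\om'')-\xi_m(\om)\big)\]
exist, with errors $O(e^{-\theta(m-i)})$ and $O(e^{-\theta(j-m)})$. They are bounded, H\"older in the sequences, and continuous in $X$. Moreover
\begin{equation}\label{lin}
\Delta_\phi=\mathsf H_iA_{i,j}\Xi_j+O(\la_{i,j}e^{-\theta(j-i)}).
\end{equation}
\end{lemm}
\begin{proof}
Write $\delta\eta_k$ and $\delta\xi_k$ for the two differences. For $k<j$, the numbers $y_k$ and $r_k$ are the same for $\om$ and $\om''$, and $|\delta x_{k+1}|\le C\la_{k,j}$. Lemma \ref{l:reg} gives $\delta\xi_k=A_k\delta\xi_{k+1}+O(\la_{k,j}^{1+\theta})$. Similarly $\delta\eta_{k+1}=\delta\eta_kA_k+O(|\delta y_k|^{1+\theta})$ for $k\geq i$. By \eqref{conf}, with $\eps$ small and fixed, both limits converge exponentially fast. The approximants are continuous in $X$ and their H\"older norms grow at most exponentially, which gives the stated regularity.

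Let $m=\lfloor(i+j)/2\rfloor$. The part $k<m$ of \eqref{Delta} is the integral of $\delta P_m$, viewed as a function of $x_m$, from $x_m(\om)$ to $x_m(\om'')$. For $k\ge i$, with $u=u_{\om_k\om_{k+1}}$,
\[\delta P_{k+1}(x)=u'(x)\,\delta P_k(u(x))+\int_{y_k(\om)}^{y_k(\om')}\pl_x\pl_y\phi_k(x,y)\,dy.\]
By bounded distortion and \eqref{conf}, $\|\delta P_m\|_{C^\theta}\le Ce^{2\eps(m-i)}\la_{i,m}$. So this part equals $\delta P_m\,\delta x_m+O(e^{2\eps(m-i)}\la_{i,m}\la_{m,j}^{1+\theta})$. In the same way, the part $k\ge m$ is $\delta y_m\,\delta Q_m$ up to the corresponding error. The two main terms add up to $\delta\eta_m\,\delta\xi_m$, and \eqref{lin} follows after decreasing $\theta$.
\end{proof}

From now on $\theta$ is fixed.

\begin{lemm}\label{l:pattern}
After decreasing $\beta_0$, there is $c_1>0$ such that the following holds in any block of large length $\ell$. Every set $W$ of words of measure at least $e^{-\beta_0\ell}$ contains $w,w',w''$ such that, for some site $j$ of the block, $w'=w$ from $j$ on, $w''=w$ up to $j$, and the triple $\om[w],\om[w'],\om[w'']$ satisfies $|\mathsf H_j\Xi_j|\ge c_1$.
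\end{lemm}
\begin{proof}
Suppose that $\mathsf H_0\Xi_0$ vanishes identically for $X_0$. If $\om''=\om$ up to $n$, then $\Xi_0=A_{0,n}\Xi_n$, so \eqref{lin} gives $\Delta_\phi=O(\la_{0,n}e^{-\theta n})$. Cut a rectangle in $R_a$ along the cylinder intervals of generation $n$ in $x$, and sum. Letting $n\to\infty$ gives $\Delta_\phi\equiv0$, contrary to Lemma \ref{l:plante}. By continuity there are thus a letter $a$ and words $v_-,v_-',v_+,v_+''$ such that $|\mathsf H_0\Xi_0|\ge c_1$, for all $X\in\mc U$, whenever the triple reads $v_-av_+$, $v_-'av_+$, $v_-av_+''$ around $0$.

Mark $n\asymp\ell$ sites of the block, at large fixed distance from each other and from the ends. By (F1) there is $\pi_0>0$ such that, outside a set of measure $e^{-cn}$, a word reads $v_-av_+$ around at least $\pi_0n$ marked sites. Call a marked site $j$ \emph{right-blocked} for $w$ if $w$ has the letter $a$ at $j$, and no word of $W$ agrees with $w$ up to $j$ and continues with $v_+''$. This depends only on $w$ up to $j$. A word of $W$ never continues with $v_+''$ at a right-blocked site. By (F1), the words of $W$ with at least $\pi_0n/3$ right-blocked sites therefore have measure at most $e^{-cn}$. The same holds for left-blocked sites, defined with $v_-'$. If $\beta_0$ is small, some $w\in W$ reads $v_-av_+$ around a site which is blocked on neither side.
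\end{proof}

\subsection{Interaction between two blocks}
Let $B_1<\dots<B_m$ have length $\ell$. Choose sites $n_0<B_1<n_1<\dots<B_m<n_m$ at distance at least $L$ from the blocks. Both $m$ and $(n_m-n_0)/\ell$ will be bounded. We write $a\lessapprox b$ if, for every $\eps>0$, we have $a\le e^{\eps\ell}b$ once $\mc U$ is small and $\ell$ is large in terms of $\eps$ and these bounds.

Let $j_t$ and $i_t$ be the sites preceding and following $B_t$. For $w_t\in\Omega_t$, define
\[\begin{gathered}
\xi^t(w_t):=\frac{\xi_{n_{t-1}}(\om[w_t])-\xi_{n_{t-1}}(\om)}{\la_{n_{t-1},j_t}(\om)},\qquad\eta^t(w_t):=\frac{\eta_{n_t}(\om[w_t])-\eta_{n_t}(\om)}{\la_{i_t,n_t}(\om)},\\
M_t(w_t):=A_{n_{t-1},n_t}(\om[w_t]),\qquad\la^t(w_t):=\la_{n_{t-1},n_t}(\om[w_t]),\qquad\widehat M_t:=M_t/\la^t.
\end{gathered}\]
By \eqref{conf} and Lemma \ref{l:lin}, $|\xi^t|$, $|\eta^t|$ and $\|\widehat M_t^{\pm1}\|$ are $\lessapprox1$.

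We call a pair $s<t$ a \emph{window}, and put $\la^{st}:=\la_{i_s,j_t}(\om[w])$. Let $\Delta^{st}$ be the second difference of $S_\phi$ between $w_s,w_s'$ and $w_t,w_t'$, the other words being fixed. With $\delta\eta:=\eta^s(w_s')-\eta^s(w_s)$ and $\delta\xi:=\xi^t(w_t')-\xi^t(w_t)$, we have
\begin{equation}\label{model}
\big|\Delta^{st}-c_{st}\,\delta\eta\,M_{s+1}\cdots M_{t-1}\,\delta\xi\big|\lessapprox\la^{st}e^{-\theta L},
\end{equation}
where $c_{st}:=\la_{i_s,n_s}(\om)\la_{n_{t-1},j_t}(\om)$, so that $c_{st}\la^{s+1}\cdots\la^{t-1}\asymp\la^{st}$. To see this, apply \eqref{lin} at $\om[w]$ and cut $A_{i_s,j_t}$ at the sites $n_s,\dots,n_{t-1}$. In each factor, and in $\mathsf H_{i_s}$ and $\Xi_{j_t}$, undo the substitutions in all blocks but the nearest. By H\"older continuity and \eqref{conf}, this produces errors of the stated size. So does replacing $\mathsf H_{i_s}$ and $\Xi_{j_t}$ by their approximants at $n_s$ and $n_{t-1}$.

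The next lemma replaces the lower bound on the temporal function which a contact form would provide.

\begin{lemm}\label{l:window}
There is $C_0\geq1$, depending only on $X_0$, with the following property. Let $\beta\in(0,\beta_0/7]$ and $K\ge C_0$. Take $m=\lceil5K\rceil$ blocks of length $\ell$, consecutive ones at distance $2L$, where $L:=\lceil12\Lambda\ell/\theta\rceil$. If $\mc U$ is small and $\ell$ is large, each $\Omega_t$ contains disjoint sets, called cells, such that:
\begin{itemize}
\item[1.] the cells cover all but $e^{-\beta\ell}$ of the measure, each has measure at least $e^{-6\beta\ell}$, and $\log\la^t$ varies by at most $1$ on each;
\item[2.] for each product of cells $W_1\times\dots\times W_m$ there is a window with $t-s\ge K/C_0$ and $\la^{st}\le e^{(C_0-K)\ell}$ on this product, such that
\begin{equation}\label{nonflat}
\PP\big(|\Delta^{st}|\le e^{-(K+C_0)\ell}\big)\le7e^{-\beta\ell}.
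\end{equation}
Here $w_s,w_s',w_t,w_t'$ are independent and conditioned to their cells, and the other words are arbitrary in theirs.
\end{itemize}
\end{lemm}
\begin{proof}
Put $\varrho:=e^{-2\Lambda\ell}$, so that $e^{-\theta L}\le\varrho^6$.

\emph{Step 1: the cells.} Divide $\Omega_t$ into at most $e^{3\beta\ell}$ classes on which $\log\la^t$ varies by at most $1$ and $\widehat M_t$ by at most $e^{-\beta\ell}$. Say that $\xi^t$ is \emph{aligned} on $W$ if $\xi^t(W)$ lies within $\varrho^2$ of an affine line, and similarly for $\eta^t$. Let $\iota(W)\in\{0,1,2\}$ count how many of the two are aligned. As long as the uncovered set has measure greater than $e^{-\beta\ell}$, choose as the next cell a subset $W$ of it, contained in one class, which maximizes $\mu_t(W)e^{\beta\ell\iota(W)}$. This gives item 1. By maximality, if $\xi^t$ is not aligned on a cell, then the $\varrho^2$-neighbourhood of any line has conditional probability at most $e^{-\beta\ell}$. The same holds for $\eta^t$.

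Fix a product of cells and a reference point in it. When $\xi^t$ or $\eta^t$ is aligned on $W_t$, let $e_t$ or $f_t$ be a unit column or row vector directing the line. Call a window \emph{flat} if $\eta^s$ and $\xi^t$ are aligned and, at the reference point,
\[|f_s\widehat M_{s+1}\cdots\widehat M_{t-1}e_t|\le e^{-\beta\ell/2}.\]

\emph{Step 2: windows which are not flat.} We claim that they satisfy
\begin{equation}\label{nonflat2}
\PP(|\Delta^{st}|\le\la^{st}\varrho^4)\le7e^{-\beta\ell}.
\end{equation}
By (F1), (F2) and item 1, we have $|\delta\eta|,|\delta\xi|\ge\varrho$ outside an event of probability $6e^{-\beta\ell}$. Put $\widehat M:=\widehat M_{s+1}\cdots\widehat M_{t-1}$. By \eqref{model}, the event in \eqref{nonflat2} implies $|\delta\eta\,\widehat M\,\delta\xi|\le C\varrho^4$. Given $w_s,w_s',w_t'$ with $|\delta\eta|\geq\varrho$, this places $\xi^t(w_t)$ within $\varrho^2$ of a line. That proves the claim if $\xi^t$ is not aligned, and the case of $\eta^s$ is symmetric. If both are aligned and $|\delta\eta|,|\delta\xi|\geq\varrho$, the directions of $\delta\eta$ and $\delta\xi$ are within $O(\varrho)$ of $\pm f_s$ and $\pm e_t$. The variation of $\widehat M$ over the cells is $\lessapprox e^{-\beta\ell}$. Hence $|\delta\eta\,\widehat M\,\delta\xi|\ge\frac12\varrho^2e^{-\beta\ell/2}$, and the event does not occur.

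\emph{Step 3: a chain of windows.} At the reference point, increasing $s$ or $t$ by one respectively lowers or raises $-\log\la^{st}$ by an amount between $\ell$ and $C\ell$, with $C$ depending only on $X_0$. Let $t_*$ be the first index with $-\log\la^{1t_*}\ge K\ell$. Starting from $(1,t_*)$, increase $s$ if $-\log\la^{st}\ge K\ell$ and increase $t$ otherwise, until $s=t_*$. All these windows satisfy $|\log\la^{st}+K\ell|\le C\ell$. If $C_0$ is large, they have $t\le m$ and $t-s\geq\max(2,K/C_0)$, they satisfy the upper bound in item 2, and for them \eqref{nonflat2} implies \eqref{nonflat}. It remains to show that they are not all flat.

Suppose that they are. Put $\tilde e_t:=\widehat M_1\cdots\widehat M_{t-1}e_t$ and $\tilde f_s:=f_s(\widehat M_1\cdots\widehat M_s)^{-1}$. For each window of the chain, the angle between $\rr\tilde e_t$ and $\ker\tilde f_s$ is $\lessapprox e^{-\beta\ell/2}$. Consecutive windows share one of these two lines. Since $t_*$ is the right end of the first window and the left end of the last, we obtain
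\begin{equation}\label{contra}
|f_{t_*}\widehat M_{t_*}^{-1}e_{t_*}|=|\tilde f_{t_*}\tilde e_{t_*}|\lessapprox e^{-\beta\ell/2}.
\end{equation}
The same bound then holds at every word of $W_{t_*}$.

Write $t=t_*$, and take $w,w',w''\in W_t$ and $j$ from Lemma \ref{l:pattern}. By Lemma \ref{l:lin}, the vectors $\eta^t(w')-\eta^t(w)$ and $\xi^t(w'')-\xi^t(w)$ are proportional to
\[(\mathsf H_j+o(1))A_{j,n_t}\quad\text{and}\quad A_{n_{t-1},j}(\Xi_j+o(1)).\]
Their lengths are $\gtrapprox e^{-\Lambda\ell}$, so their directions are within $O(\varrho)$ of $\pm f_t$ and $\pm e_t$. Since $A_{j,n_t}M_t(w)^{-1}A_{n_{t-1},j}=I$ and $|\mathsf H_j\Xi_j|\ge c_1$, estimate \eqref{conf} gives $|f_t\widehat M_t(w)^{-1}e_t|\gtrapprox1$. This contradicts \eqref{contra}.
\end{proof}

\subsection{Non-concentration of the Jacobians and cancellation}

\begin{lemm}\label{l:nc}
There is $\kappa_0\in(0,1)$ such that for $\phi\in\{j_u,j_s\}$, any block of length $\ell$, and any interval $I$ of length $\rho\geq e^{-\kappa_0\ell}$, we have $\PP(S_\phi\in I)\le C\rho^{\kappa_0}$.
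\end{lemm}
\begin{proof}
We may assume that $\rho$ is small. Let $\ell'$ be the largest integer with $e^{-2C_0\ell'}\ge2\rho$. If $\kappa_0$ is small, the blocks of Lemma \ref{l:window}, with length $\ell'$, $K=C_0$ and $\beta=\beta_0/7$, fit inside our block. Condition on the symbols outside them. The conditional law is within a bounded factor of the product measure. On a product of cells, with the words other than $w_s,w_t$ fixed, two applications of Cauchy--Schwarz give
\[\PP(S_\phi\in I)^4\le\PP(|\Delta^{st}|\le2\rho)\le7e^{-\beta\ell'}.\]
The words outside the cells contribute $O(e^{-\beta\ell'})$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{p:main}]
We choose the constants in the following order. Let $\kappa:=\kappa_0^2/(21C_0)$, and let $\eps_*$ be given by Theorem \ref{th3} of the appendix. Let $\beta:=\min(\beta_0/7,\eps_*)$ and $\kappa':=\beta/(8C_0)$, and let $k,\eps$ be given by Theorem \ref{th3}. Then choose $K_1$ large, and finally $\mc U$ and $h_0$ small. Set
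\[\ell:=\lfloor|\log h|/K_1\rfloor,\qquad K:=|\log h|/\ell-5C_0,\qquad R:=e^{7C_0\ell}.\]
We use the blocks of Lemma \ref{l:window}, with $\phi=\tau$. It suffices to bound the expectation on each product of cells. The window $(s,t)$ given by the lemma satisfies
\begin{equation}\label{ready}
\la^{st}/h\le R^{6/7},\qquad\PP\big(|\Delta^{st}|/h\le R^{4/7}\big)\le R^{-\kappa'}.
\end{equation}
Select $k$ blocks evenly spaced between $B_s$ and $B_t$. Fix the words in all blocks except these and $B_s,B_t$, and absorb them into $\om$. The remaining $k+2$ blocks admit sites $n_i$ as above at distance $L'\geq cK\ell/k$. We apply \eqref{model} to this new family and rescale by constants. For $K_1$ large, this gives
\[\Delta^{st}/h=(\eta-\eta')M_1\cdots M_k(\xi-\xi')+O(R^{-1}).\]
Here $\eta,M_1,\dots,M_k,\xi$ are independent, $\eta',\xi'$ are independent copies, $|\eta|\le R$, $|\xi|\le1$, and $\|M_i^{\pm1}\|\lessapprox1$ by item 1. Hypothesis (ii) of Theorem \ref{th3} follows from \eqref{ready}.

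Up to additive constants and errors $O(e^{-cL'})$, the logarithms of the moduli of the diagonal entries of $M_i$ are $-S_{j_u}$ and $-S_{j_s}$ for the corresponding block. The law of its word has density at most $Ce^{6\beta\ell}$ with respect to the measure in Lemma \ref{l:nc}. So each diagonal entry lies in a given interval of length $\rho\in[R^{-3},1]$ with probability at most
\[e^{7\beta\ell}\max(\rho,e^{-\kappa_0\ell})^{\kappa_0}\le R^{\eps_*}\rho^\kappa.\]
This is hypothesis (i). By Cauchy--Schwarz in $w_s$ and $w_t$, and Theorem \ref{th3},
\[|\EE\,e^{iS_\tau/h}|^4\le\EE\,e^{i\Delta^{st}/h}\le R^{-\eps}+O(R^{-1}).\qedhere\]
\end{proof}

\section{Proof of the main theorems}

Theorem \ref{th1} follows from Theorem \ref{th2} with $V=0$ and $V=-\nu_u$, since the functions $\nu_u$ and $\nu_s$ are uniformly H\"older for $X$ near $X_0$. Once the transfer operator is estimated, the deduction is classical \cite{Po,Do,PaPo}. We go through it to show that the constants are uniform.

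\begin{proof}[Proof of Theorem \ref{th2}]
\emph{Step 1: the transfer operator.} Replace $\tau$ and $\int_0^\tau V\circ\varphi_t\,dt-\Pr(V)\tau$ by cohomologous functions $\tau^+$ and $g$ of the future, with $g$ normalized. These are uniformly H\"older. Subscripts now denote Birkhoff sums. Let
\[\mc L_zu(\om):=\sum_{\sigma\om'=\om}e^{(g-z\tau^+)(\om')}u(\om'),\qquad\mc L_01=1,\]
act on the functions on the one-sided shift whose $n$-th variation is at most $|u|_*e^{-\theta_1n}$, where $\theta_1>0$ is small. For $|\Im z|=1/h$, put $\|u\|_h:=\|u\|_\infty+h|u|_*$. Let $\mc G$ contain all $g-(\Re z)\tau^+$ with $|\Re z|\le1$.

Take $n=\lceil C_3|\log h|\rceil$ with $C_3$ large, and write $\mc L_z^nu(\om)$ as a sum over words of length $n$. Extend each word to the past in a way depending only on its first letter. Use the blocks of Proposition \ref{p:main}, with the origin moved to $\lfloor n/2\rfloor$, and group the words which agree outside their blocks. Within a group, $u$ is constant up to $O(h\|u\|_h)$, and $\tau_n^+-S_\tau$ is constant up to $O(h^2)$. The positive weights are proportional to $\prod_t\mu_t(w_t)$ up to a factor $1+O(h^c)$, because the blocks are far apart. Hence
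\[\|\mc L_z^nu\|_\infty\le Ch^ce^{C|\Re z|n}\|u\|_h.\]
We also have the Lasota--Yorke inequality
\[\|\mc L_z^ku\|_h\le Ce^{C|\Re z|k}\big(\|u\|_\infty+e^{-\theta_1k}\|u\|_h\big).\]
Together they give $\|\mc L_z^{2n}\|_h\le1/2$ for $|\Re z|\le\gamma$ and $h<h_0$, if $\gamma$ and $h_0$ are small.

For $|\Im z|\le1/h_0$ we use compactness. The operators for $X\in\mc U$ are close in norm to a compact family of operators with the roof function of $X_0$. Since $X_0$ is mixing, the latter have spectral radius less than $1$ for $z\in i\rr\setminus\{0\}$. Near $z=0$ they have a simple leading eigenvalue with nonzero derivative, and the rest of their spectrum lies in a disc of radius less than $1$; see \cite[Chapters 4 and 6]{PaPo}. After shrinking $\mc U$ and $\gamma$, the operator $(1-\mc L_z)^{-1}$ is thus holomorphic in $\Re z\geq-\gamma$, apart from a simple pole of rank one at $0$, and uniformly
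\begin{equation}\label{res}
\|z(1-\mc L_z)^{-1}\|\le C(1+|z|)^C,\qquad|\Re z|\le\gamma.
\end{equation}

\emph{Step 2: correlations.} The flow with its equilibrium state is the quotient of $\Sigma\times\rr$ by $(\om,t+\tau^+(\om))\sim(\sigma\om,t)$, with measure proportional to $\mu_g\times dt$, where $\mu_g$ is the Gibbs measure of $g$. Let $\chi$ be a smooth step from $0$ to $1$, and put
\[\hat f_z(\om):=\int e^{-zt}\big(\chi(t)-\chi(t-\tau^+(\om))\big)f(\om,t)\,dt.\]
Up to the normalizing factor and an entire function bounded in vertical strips, the Laplace transform of $\int f_1(f_2\circ\varphi_t)$ is
\[\sum_{n\ge0}\int\hat f_{1,-z}\,(\hat f_{2,z}\circ\sigma^n)\,e^{-z\tau_n^+}d\mu_g.\]
Write $\hat f_{1,-z}=\sum_{j\ge0}a_j\circ\sigma^{-j}$ and $\hat f_{2,z}=\sum_{k\geq0}b_k\circ\sigma^{-k}$, where $a_j,b_j$ depend on the symbols in $[0,2j]$ and are exponentially small in $j$. The pair $(j,k)$ contributes
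\[\int b_ke^{-z\tau_k^+}(1-\mc L_z)^{-1}\big(a_je^{z\tau_j^+}\big)d\mu_g,\]
up to $|j-k|$ entire terms of size $O(e^{C\gamma(j+k)}\|a_j\|_\infty\|b_k\|_\infty)$. For small $\theta_1$ and $\gamma$ the sum over $(j,k)$ converges. So the Laplace transform obeys \eqref{res}, with a factor $\|f_1\|_{C^1}\|f_2\|_{C^1}$. Mollify $f_2$ along the flow at scale $\delta$ and shift the contour. The left side of \eqref{mix} is then at most $C(\delta+\delta^{-C}e^{-\gamma t})\|f_1\|_{C^1}\|f_2\|_{C^1}$. Optimizing in $\delta$ proves item 1.

\emph{Step 3: zeta functions and resonances.} By \cite[Chapter 10]{PaPo}, the symbolic zeta function is meromorphic and nonzero in a half-plane $\Re z>-c$ determined by the H\"older data. Its poles, with multiplicity, come from the eigenvalue $1$ of $\mc L_z$. Here $z=s-\Pr(V)$. By Step 1, its only pole in $\Re z>-\gamma$ is a simple one at $0$.

The sides of the rectangles lie in finitely many weak leaves, so they meet finitely many closed orbits, and all other closed orbits are coded exactly once. The exceptional orbits contribute finitely many factors $(1-e^{(g_n-z\tau^+_n)(\om)})^{\pm1}$, or the corresponding factors for the underlying primitive orbits. Since $g_n\le C-cn$, these are holomorphic and nonzero in a uniform half-plane $\Re z>-c$. This proves item 2.

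Finally, the resonances of $-X+V$ are the zeros of the entire continuation of
\[\exp\Big(-\sum_{\mc O}\sum_{n\geq1}\frac{e^{n\int_{\mc O}(V-s)dt}}{n\,|\det(1-\mathsf P_{\mc O}^{-n})|}\Big),\]
where $\mathsf P_{\mc O}$ is the linearized Poincar\'e map \cite{GLP,DyGu}. If $T$ is the period of $\mc O$, then $|\det(1-\mathsf P_{\mc O}^{-n})|^{-1}=e^{-n\int_{\mc O}\nu_sdt}(1+O(e^{-cnT}))$. So in a uniform half-plane $\Re s>s_0-c$, this function is $1/\zeta_{X,V-\nu_s}$ times a nonvanishing holomorphic function. Item 3 follows from item 2, applied with a larger set $\mc B$.
\end{proof}

\appendix
\section{A sum-product estimate for triangular matrices}\label{app}

Fourier decay of multiplicative convolutions is known in $\rr$, in $\rr^n$ and in semisimple algebras \cite{Bo,Li,HeSa}, under non-concentration near proper affine subspaces. Our matrices lie in an algebra which is not semisimple, and we know nothing about their off-diagonal entry, or about the joint law of their diagonal entries. We write $p(M)$ and $r(M)$ for the first and second diagonal entries of a lower triangular $2\times2$ matrix $M$.

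\begin{theo}\label{th3}
For every $\kappa\in(0,1)$ there is $\eps_*>0$, and for every $\kappa'>0$ there are then $k\in\mathbb N$ and $\eps>0$, such that the following holds for large $R$. Let $\eta,M_1,\dots,M_k,\xi$ be independent and finitely supported. Here $\eta$ is a row vector with $|\eta|\le R$, $\xi$ is a column vector with $|\xi|\le1$, and the $M_j$ are lower triangular with $\|M_j^{\pm1}\|\le R^\eps$. Let $\eta',\xi'$ be independent copies. Assume that
\begin{itemize}
\item[(i)] each diagonal entry of each $M_j$ lies in any given interval of length $\rho\in[R^{-3},1]$ with probability at most $R^{\eps_*}\rho^\kappa$;
\item[(ii)] $\PP(|(\eta-\eta')M(\xi-\xi')|\le R^{1/2})\le R^{-\kappa'}$ for every value $M$ of $M_1\cdots M_k$.
\end{itemize}
Then $\EE\exp\big(i(\eta-\eta')M_1\cdots M_k(\xi-\xi')\big)\le R^{-\eps}$.
\end{theo}

We use Bourgain's theorem \cite{Bo}, as stated in \cite[Theorem 1.1]{OSS}. For every $s>0$ there are $\eps>0$ and $n$ such that the following holds for small $\delta$. If a probability measure on $[-1,1]$ gives mass less than $\rho^s$ to all balls of radius $\rho\in[\delta,\delta^\eps]$, then the Fourier transform of its $n$-fold multiplicative convolution is at most $\delta^\eps$ in modulus at frequencies in $[\delta^{-1},2\delta^{-1}]$.

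The proof of Theorem \ref{th3} follows the usual route from a large Fourier coefficient to an approximate module, as in \cite{Bo,HeSa}. The additional ingredient is the next lemma, which says that the ring generated by our matrices contains an interval of scalars. Let $\langle A\rangle_n$ be the set of signed sums of at most $n$ products of at most $n$ elements of $A$.

\begin{lemm}\label{l:ring}
For every $\kappa\in(0,1)$ there are $\eps_*>0$ and $n$ such that the following holds for large $R$. Let $a$ be a random lower triangular matrix with $\|a-I\|\le1/4$ and support $A$, satisfying {\rm(i)} with $2\eps_*$ in place of $\eps_*$. Then every $tI$ with $0\le t\le R^{-1/4}$ is within $nR^{-3}$ of $\langle A\rangle_n$.
\end{lemm}
\begin{proof}
Call a lower triangular matrix \emph{attainable} if it is within $nR^{-3}$ of $\langle A\rangle_n$, with $n$ bounded in terms of $\kappa$. Attainable matrices are bounded, and boundedly many sums and products of them are attainable. Put $\rho:=R^{-\kappa/40}$.

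\emph{Step 1: each $t\in[-\rho,\rho]$ equals $p(b)$ for some attainable $b$, and likewise for $r$.} If $\eps_*$ is small, Bourgain's theorem applies to $p(a)/2$, with $s=\kappa/4$, at all frequencies between $c\rho^{-1}$ and $CR^6$. Taking a symmetrized additive convolution power of the resulting measure, we get a probability measure $\mu$ on $p(\langle A\rangle_n)$ with $\hat\mu\ge0$, and $\hat\mu(\zeta)\le|\zeta|^{-2}$ for $\rho^{-1}\le|\zeta|\le R^6$. Let $\psi\geq0$ be smooth and supported in $[-1,1]$, with integral $1$ and $\hat\psi\ge0$. The mollification of $\mu$ at scale $R^{-3}$ has density
\[\frac1{2\pi}\int\hat\mu(\zeta)\hat\psi(R^{-3}\zeta)\cos(t\zeta)\,d\zeta.\]
For $|t|\le\rho$, the range $|\zeta|\le\rho^{-1}$ contributes at least $c>0$ and the rest contributes $O(\rho)$. So the density is positive at $t$.

\emph{Step 2: attainable segments.} Let $a,a'$ be independent copies. Both diagonal entries of $a-a'$ have modulus at most $\rho$ with probability at least $\rho^2$. One of them has modulus at most $\rho^{3/\kappa}$ with probability $O(R^{2\eps_*}\rho^3)$. So there is an attainable $b_0$ whose diagonal entries have modulus in $[\rho^{3/\kappa},\rho]$.

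If $p(Y)=0$, then $bY=r(b)Y$ for every lower triangular $b$. By Step 1, if such a $Y$ is attainable, so is $tY$ for $|t|\le\rho$. Choose attainable $b(t)$ with $p(b(t))=t$, for $t\in[0,\rho]$. Let $\mc C$ be the closed symmetric convex hull of the defects $b(t+t')-b(t)-b(t')$. It lies in the plane $\{p=0\}$, and by Carath\'eodory's theorem all elements of $\rho\,\mc C$ are attainable.

We claim that $D(t):=b(t)-(t/\rho)b(\rho)$ lies in $3\mc C$; this is the Hyers--Ulam argument. Let $l$ be a linear form bounded by $1$ on $\mc C$, and put $m:=\sup|l\circ D|<\infty$. For $t\le\rho/2$ we have $D(2t)-2D(t)\in\mc C$, so $|l(D(t))|\le(m+1)/2$. For $t>\rho/2$ we use $D(t)+D(\rho-t)\in\mc C$. Thus $m\le(m+1)/2+1$, so $m\le3$, and the claim follows by duality.

Therefore $b_0D(t)=r(b_0)D(t)$ is attainable. With $Y_1:=b_0b(\rho)$, all $tY_1$ with $|t|\le1$ are attainable, and $|p(Y_1)|\ge\rho^{4/\kappa}=R^{-1/10}$. Using $Yb=p(b)Y$ when $r(Y)=0$, we find in the same way $Y_2$ with $|r(Y_2)|\geq R^{-1/10}$ and $tY_2$ attainable for $|t|\le1$.

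\emph{Step 3: scalars.} One of $Y_1,Y_2,Y_1+Y_2$, say $Y$, has both diagonal entries of modulus at least $R^{-1/10}/2$. Hence $|\det Y|\ge R^{-1/4}$. By Cayley--Hamilton, $t(\det Y)I=t({\rm tr}\,Y)Y-(tY)Y$ is attainable for $|t|\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Suppose that the conclusion fails. Put $\eps_j:=10^{j+1}\eps$ and $K:=R^{6/k+\eps_k}$. We take $k$ large and then $\eps$ small, so that $K$ is as small a power of $R$ as we wish. Below, $C$ depends only on $\kappa$.

\emph{Step 1: sets of large Fourier coefficients.} For $0\le j\le k$ and a row vector $\zeta$, put
\[V_j:=M_{j+1}\cdots M_k(\xi-\xi'),\qquad F_j(\zeta):=\EE\,e^{i\zeta V_j}\in[0,1].\]
Note that $|V_j|\le R^{1/2}$. For a random row vector $\zeta$, let
\[G_j(\zeta):=\sup_M\ \EE_{\xi,\xi'}\ \sup_{t\in\rr}\ \PP_\zeta\big(|\zeta M(\xi-\xi')-t|\le R^{1/2}\big),\]
where $M$ ranges over the values of $M_{j+1}\cdots M_k$. Adding an independent vector to $\zeta$ does not increase $G_j$, and $G_j(\zeta M)\le G_{j-1}(\zeta)$ for each value $M$ of $M_j$. By (ii) and Cauchy--Schwarz, $G_0(\eta)\le2R^{-\kappa'/2}$.

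Put $R_j:=3R(3R^\eps)^j\le R^{3/2}$. Call a nonempty set $H\subset R^{-1}\zz^2\cap B(0,R_j)$ \emph{$j$-admissible} if $F_j\ge R^{-\eps_j}$ on $H$, and the uniform law on $H$ has $G_j\le R^{\eps_j-\kappa'/2}$. We need the following observation.

\smallskip
\noindent$(*)$ \emph{If $|\zeta|\le R_j-1$, $\EE F_j(\zeta)\ge R^{-\eps_j/3}$ and $G_j(\zeta)\le R^{\eps_j/3-\kappa'/2}$, then the rounding of $\zeta$ to $R^{-1}\zz^2$ lies in some $j$-admissible set with probability at least $R^{-\eps_j/2}$.}
\smallskip

Indeed, rounding changes $F_j$ by at most $R^{-1/2}$ and at most doubles $G_j$. The points where $F_j\ge R^{-\eps_j}$ carry mass at least $\frac12R^{-\eps_j/3}$. Discard the atoms of mass below $R^{-6}$ and sort the others into $O(\log R)$ dyadic classes by mass. The heaviest class has the required properties.

By assumption, $(*)$ applies to $\eta-\eta'$ with $j=0$. Let $H$ be $(j-1)$-admissible, and let $\zeta,\zeta'$ be independent and uniform on $H$. Then $\EE F_j(\zeta M_j)=\EE F_{j-1}(\zeta)\ge R^{-\eps_{j-1}}$. By Cauchy--Schwarz in $V_j$, we get $\EE F_j(\zeta M_j-\zeta'M_j')\ge R^{-2\eps_{j-1}}$, where $M_j'$ is an independent copy. So there are a value $M'$, and a set $A$ of values of $M_j$ with probability at least $K^{-1}$, such that $(*)$ applies to $\zeta M-\zeta'M'$ for every $M\in A$.

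In particular, admissible sets exist for all $j\le k$. Their maximal cardinalities lie between $1$ and $R^6$, so for some $j$ the maximal cardinality grows by a factor at most $R^{6/k}$ from $j-1$ to $j$. Fix this $j$, a $(j-1)$-admissible set $H$ of maximal cardinality, and the corresponding $M'$ and $A$. For each $M\in A$, with probability at least $K^{-1}$, the rounding of $\zeta M-\zeta'M'$ lies in a set of at most $K|H|$ points. At the cost of a factor $K^{-C}$ in its probability, we may assume that $A$ has diameter at most $R^{-\eps}/4$.

\emph{Step 2: an approximate module.} Let $|\cdot|$ now denote covering numbers at scale $R^{-1}$. We use the Balog--Szemer\'edi--Gowers theorem, Ruzsa's triangle inequality and covering lemma, and the Pl\"unnecke--Ruzsa inequality \cite[Chapters 2 and 6]{TaVu}. They transfer to covering numbers by rounding. Our matrices change covering numbers by factors at most $K^C$. Write $E\sim E'$ if $|E-E'|\le K^C|E|^{1/2}|E'|^{1/2}$.

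By Balog--Szemer\'edi--Gowers, for $M\in A$ there are $H_M,H_M'\subset H$, of density at least $K^{-C}$, with $H_MM\sim H_M'M'$. In particular $H_M\sim H_M$ and $H_M'\sim H_M'$. Apply Cauchy--Schwarz to the sets $H_M\times H'_M$. We find $M_*\in A$, and $A'\subset A$ of probability at least $K^{-C}$, such that $H_M\cap H_{M_*}$ and $H_M'\cap H'_{M_*}$ have density at least $K^{-C}$ for all $M\in A'$. Put $H_*:=H_{M_*}$. By the triangle inequality, for $M\in A'$,
\[H_*M\sim H_MM\sim H_M'M'\sim H'_{M_*}M'\sim H_*M_*.\]
Thus $H_*a\sim H_*$ for all $a\in A'':=A'M_*^{-1}$.

Let $T$ be the $R^{-1}$-neighbourhood of $H_*-H_*$. Then $T+T$, and $Ta$ for $a\in A''$, are covered by $K^C$ translates of $T$. This property of $a$ passes to negatives, sums and products, with larger $C$. The law of $M_jM_*^{-1}$ conditioned on $A'$ satisfies the assumptions of Lemma \ref{l:ring}. Since $H_*\subset B(0,R^{3/2})$, we conclude that
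\begin{equation}\label{module}
|H_*+tH_*|\le K^C|H_*|\qquad\text{for all }t\in[0,R^{-1/4}].
\end{equation}

\emph{Step 3: contradiction.} Let $\zeta_1,\dots,\zeta_4$ be independent and uniform on $H_*$. By \eqref{module} and Cauchy--Schwarz, $|\zeta_1+t\zeta_2-\zeta_3-t\zeta_4|\le2R^{-1}$ with probability at least $K^{-C}/|H_*|$. Summing over $\zeta_3$, the point $\zeta_1+t(\zeta_2-\zeta_4)$ is within $2R^{-1}$ of $H_*$ with probability at least $K^{-C}$. At such points $F_{j-1}\ge K^{-1}/2$. We use $F_{j-1}\ge0$ and average over $t\in[0,R^{-1/4}]$ to get
\[\begin{split}
K^{-C}\le\EE\,F_{j-1}\big(\zeta_1+t(\zeta_2-\zeta_4)\big)&\le\EE\min\Big(1,\frac{2R^{1/4}}{|(\zeta_2-\zeta_4)V_{j-1}|}\Big)\\
&\le2R^{-1/4}+K^CR^{-\kappa'/2}.
\end{split}\]
The last inequality is the bound on $G_{j-1}$ for $H$. This is impossible when $K$ is a small enough power of $R$.
\end{proof}

\end{document}
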